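# Rigidity of uniformly expanding random walks via Gaussian smoothing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the stationary measures of a volume-preserving random walk by $C^1$ diffeomorphisms of a closed manifold, assuming only uniform expansion and a finite first moment. Zero Lyapunov exponents are allowed, and no gap between exponents is required. For compactly supported walks, and for their dissipative perturbations, we prove equidistribution without Cesàro averaging. We also bound the Furstenberg entropy of any ergodic stationary measure by the contraction rate of an invariant subbundle.

## 1. Introduction

This paper concerns random walks by $C^1$ diffeomorphisms of a closed manifold. We show that the uniform expansion condition of Brown, Eskin, Filip and Rodriguez Hertz [BEFRH] suffices, by itself, to classify the stationary measures of a volume-preserving walk. The results are listed in §1.1. The main technical statement is Theorem 3.1.1, which says that the walk contracts certain $L^q$ energies.

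### 1.1. Random dynamics

Let $Q$ be a closed connected smooth manifold of dimension $d\ge2$. Fix a smooth metric $\sigma_0$, with distance $d_Q$ and volume measure $\mathrm{vol}$ of total mass one. For $g\in\mathrm{Diff}^1(Q)$ put $\ell(g)=\log\max(\mathrm{Lip}\,g,\mathrm{Lip}\,g^{-1})$. For a subspace $W\subset T_xQ$, let $J(g,W)$ be the logarithm of the Jacobian of $D_xg|_W$.

Let $\mu$ be a probability measure on $\mathrm{Diff}^1(Q)$ with convolution powers $\mu^{(n)}$. Write
$$Pm=\int g_*m\,d\mu(g),\qquad P\phi=\int\phi\circ g\,d\mu(g)$$
for measures $m$ and functions $\phi$. A probability measure $\nu$ is *stationary* if $P\nu=\nu$. We call $\mu$ *conservative* if its support preserves $\mathrm{vol}$. Orbits are taken under the group generated by the support. **We always assume that $\int\ell\,d\mu<\infty$.**

**Definition 1.1.1** ([BEFRH]). The measure $\mu$ is *uniformly expanding in dimension $k$* if there are $N$ and $c>0$ with $\int J(g,W)\,d\mu^{(N)}(g)\ge c$ for every $k$-plane $W$ tangent to $Q$. It is *uniformly expanding* if this holds for all $1\le k<d$.

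**Theorem 1.1.2** (Classification). *Suppose $\mu$ is conservative and uniformly expanding. Then every ergodic stationary measure is either $\mathrm{vol}$ or the uniform measure on a finite orbit.*

**Theorem 1.1.3** (Equidistribution). *Let $\mathcal K\subset\mathrm{Diff}^1(Q)$ be compact, and let $\mu_0\in\mathrm{Prob}(\mathcal K)$ be conservative and uniformly expanding. Every $\mu$ in a weak-$*$ neighborhood of $\mu_0$ in $\mathrm{Prob}(\mathcal K)$ has exactly one non-atomic stationary measure $\nu_\mu$. Moreover:*

*(i) There are $C,c>0$ such that for all probability measures $m$, Lipschitz functions $\phi$ and $n\geq 1$,*
$$|P^nm(\phi)-\nu_\mu(\phi)|\le C\|\phi\|_{\rm Lip}\Big(e^{-cn}+\sup_x m\big(B(x,e^{-cn})\big)\Big)^{c}.$$

*(ii) If the orbit of $x$ is infinite, then $P^n\delta_x\to\nu_\mu$.*

For conservative $\mu$ we have $\nu_\mu=\mathrm{vol}$, so every orbit is finite or dense.

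**Example 1.1.4.** Let $Q$ be a quotient of a connected noncompact simple Lie group $G$ with finite center by a cocompact lattice. Let $\mu_0$ be compactly supported on $G$, with support generating a subgroup that is Zariski dense in the adjoint representation. Vectors in nontrivial irreducible summands of $\bigwedge^k\mathfrak g$ grow uniformly, by Furstenberg's theorem (see [FK]). No nonzero decomposable vector is invariant for $0<k<\dim G$. So $\mu_0$ is uniformly expanding, and Theorem 1.1.3 applies to its $C^1$ perturbations.

The intermediate dimensions cannot be dropped from the hypothesis. The diagonal action of $\mathrm{SL}_2(\mathbb Z)$ on $\mathbb T^2\times\mathbb T^2$ is uniformly expanding in dimensions $1$ and $3$, and it preserves the diagonal.

**Definition 1.1.5.** Let $\nu$ be stationary. Its *Furstenberg entropy* is $h_\mu(\nu)=\int D_{\rm KL}(g_*\nu\,\|\,\nu)\,d\mu(g)$. A measurable subbundle $V\subset TQ$ is *invariant* if $D_xg\,V(x)=V(gx)$ for $\mu\times\nu$-a.e. $(g,x)$. The sum of its Lyapunov exponents is $\chi(V)=\iint J(g,V(x))\,d\mu\,d\nu$.

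Theorem 1.1.2 is deduced from Theorem 1.1.3 and the next result, which assumes neither expansion nor volume preservation.

**Theorem 1.1.6** (Entropy and invariant subbundles). *For every ergodic stationary measure $\nu$ there is an invariant subbundle $V$, possibly zero, with*
$$h_\mu(\nu)\le-\chi(V).$$
*In particular, if no invariant subbundle has $\chi(V)<0$, then every element of $\operatorname{supp}\mu$ preserves $\nu$.*

### 1.2. Outline and general remarks

**1.2.1. Previous results.** Rigidity of stationary measures goes back to [BFLM] and [BQ] in the homogeneous setting, and to [BRH] and [Ch] on surfaces.

In arbitrary dimension, [BEFRH] treats finitely supported measures on $C^\infty$ diffeomorphisms. In that setting it proves the last sentence of Theorem 1.1.6. Under the hypotheses of Theorem 1.1.2, it shows that an ergodic stationary measure *without zero exponents* is finitely supported or absolutely continuous. Ergodicity of volume is obtained there under an additional gap assumption.

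Three later papers allow zero exponents, each under a uniform gap condition.

- Bénard and Zhang [BZ] prove uniqueness of $\nu_\mu$ and part (ii) of Theorem 1.1.3 for $C^2$ walks. They assume total ergodicity, together with gap and pinching conditions stronger than uniform expansion. In Example 1.1.4 they cover $\mathrm{SO}(2,1)$ and $\mathrm{SO}(3,1)$.
- The paper [BEFRH2] gives criteria for absolute continuity of invariant measures of smooth walks with a gap.
- DeWitt, Dolgopyat and Zhang [DDZ] prove ergodicity of volume for $C^3$ walks with a codimension one gap. Under uniform expansion in dimension $d-1$ alone, [DD] had obtained finitely many ergodic components. Theorem 3.1.2 below shows that there is only one, already in class $C^1$.

The bound on $h_\mu(\nu)$ by the sum of *all* negative exponents is a form of the invariance principle [Le, AV]. See [BRH2] for an exact formula for discrete walks.

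**1.2.2. The role of Gaussian smoothing.** As in [BFLM, BH, BZ], we pass from positive dimension to almost full dimension and then apply a spectral gap. The middle step is done differently here, with no projection theorem, stable manifolds or drift argument.

We smooth a measure by a Gaussian whose shape is an inner product. After averaging over scales, the entropy of the result is a geodesically convex function of that inner product. The dynamics moves the inner product. We choose a Riemannian metric for which these moves have mean almost zero, and apply Jensen's inequality.

The formulas of §2.3 are $L^q$ versions of identities from information theory [GSV, PP], which also underlie stochastic localization [El]. The metric of §4 is modeled on harmonic metrics [Co] and on the continuity method of [UY].

**1.2.3. What is not proved.** Unlike [BEFRH], we treat only compact manifolds. We obtain no rate in Theorem 1.1.3(ii). We do not settle the conjecture in [BEFRH, §1.1] that, for symplectic walks expanding isotropic subspaces, hyperbolic stationary measures live on submanifolds.

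**1.2.4. Some notational conventions.** We write $gm$ for $g_*m$, and $\mathbb E$ for expectation. Matrices carry the Hilbert–Schmidt norm. For a symmetric matrix $B$, we write $B^\circ$ for its traceless part and $B_-\geq0$ for its negative part. The constant $C$ may change from line to line.

## 2. Technical preliminaries

### 2.1. Spaces of inner products

Let $p$ be an inner product on a $d$-dimensional space. For a $p$-symmetric operator $A$, put $\exp_pA=p(e^A\cdot,e^A\cdot)$, and let $\log_p$ be the inverse map. With $\operatorname{dist}(p,\exp_pA)=\|A\|$, the inner products form a symmetric space of nonpositive curvature. Hence $\log_p$ is $1$-Lipschitz, and the distance between two geodesics is a convex function of time.

An integrable random point $z$ has a *barycenter*, the unique $p$ with $\mathbb E\log_pz=0$. For bounded $z$ it minimizes $\mathbb E\operatorname{dist}(\cdot,z)^2$. By [St],
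$$\operatorname{dist}(\operatorname{bar}z,\operatorname{bar}z')\le\mathbb E\operatorname{dist}(z,z').\tag{2.1}$$
If all values of $z$ have the same volume form, then so does the barycenter.

For a subspace $W$, let $j_W(p)$ be the logarithm of the $p$-volume of a fixed basis of $W$. Its differential at $p$ is $A\mapsto\operatorname{tr}(A\Pi^p_W)$, where $\Pi_W^p$ is the orthogonal projection onto $W$. So $j_W$ is $\sqrt d$-Lipschitz. Note that $J(g,W)=j_W(g^*\sigma_0)-j_W(\sigma_0)$.

### 2.2. Negative moments

Write $\hat Dg=|\det Dg|^{-1/d}Dg$.

**Lemma 2.2.1.** *Let $\mu_0\in\mathrm{Prob}(\mathcal K)$ be conservative. The following hold for some $\alpha,\tau\in(0,1)$ and $C$.*

*(a) If $\mu_0$ is uniformly expanding in dimension $d-1$, then $\int|(Dg^{-1})^*\xi|^{-\alpha}d\mu_0^{(n)}\le C\tau^n$ for all unit covectors $\xi$.*

*(b) If $\mu_0$ is uniformly expanding in dimension $1$, then for all $\mu$ near $\mu_0$, all unit vectors $v$ and all $x\neq y$,*
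$$\int|\hat Dg\,v|^{-\alpha}d\mu^{(n)}\le C\tau^n,\qquad\int d_Q(gx,gy)^{-\alpha}d\mu^{(n)}\le C\big(\tau^nd_Q(x,y)^{-\alpha}+1\big).$$

*Proof.* For volume-preserving $g$ we have $\log|(Dg^{-1})^*\xi|=J(g,\ker\xi)$. In both cases, the inequality $e^{-t}\le1-t+t^2$ for $|t|\le1$ shows that the relevant moment for $\mu_0^{(N)}$ is uniformly less than $1$ when $\alpha$ is small. Iterating gives (a).

In (b), iteration gives $N'$ with $\int|Dg\,v|^{-\alpha}d\mu_0^{(N')}\le1/4$. By equicontinuity, the bound $1/3$ holds for $\mu$ near $\mu_0$, for both $Dg$ and $\hat Dg$. Linearizing near the diagonal gives
$$\int d_Q(gx,gy)^{-\alpha}d\mu^{(N')}\le\tfrac12d_Q(x,y)^{-\alpha}+C.$$
Iterate these inequalities. ∎

### 2.3. Gaussian smoothing

**2.3.1. Setup.** Let $\gamma$ be the standard Gaussian density on $\mathbb R^d$, and let $m\ne0$ be a compactly supported finite measure. Let $0\le\lambda\le1$ and $q=1+\lambda$. Put
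$$u=m*\gamma,\qquad b=\nabla\log u,\qquad\Sigma=\mathrm{Id}+\nabla^2\log u,\qquad\langle F\rangle=\int u^qF\,dy.$$
Let $X$ have law proportional to $m$, let $Z$ be an independent standard Gaussian, and put $Y=X+Z$. Then $y+b(y)$, $\Sigma(y)$ and $\nabla\Sigma(y)$ are the mean, covariance and third central moment of $X$ given $Y=y$. In particular $\Sigma\ge0$. Also, $\Sigma$ and its derivatives are bounded and $b$ grows at most linearly, which justifies the integrations by parts below.

**Lemma 2.3.2.** *For every $k\geq1$ we have $\langle|b|^k+\|\Sigma\|^k+|\nabla\Sigma|^k\rangle\le C_k\langle1\rangle$, where $C_k$ is independent of $m$ and $\lambda$.*

*Proof.* Up to sign, the three quantities are the first three cumulants of $Z$ given $Y$. So it suffices to bound $\langle\mathbb E[|Z|^k\mid Y]\rangle$ for all $k$. We have
$$u\,\mathbb E[|Z|^k\mid Y]=m*(|z|^k\gamma)\le C_k\,m*\gamma*\gamma=C_k\,u*\gamma.$$
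The inequalities of Hölder and Young give $\int u^\lambda(u*\gamma)\le\|u\|_q^q$. ∎

For a symmetric matrix $B$, let $\partial_B$ denote the derivative at $s=0$ when $m$ is replaced by $e^{sB}m$. For a smooth function $f$ on symmetric matrices, put
$$\mathcal G_Bf=\sum_{i,j}B_{ij}\,D^2f(\partial_i\Sigma,\partial_j\Sigma)+Df\big(B\Sigma+\Sigma B-2\Sigma B\Sigma\big),$$
with the derivatives of $f$ evaluated at $\Sigma$.

**Lemma 2.3.3.** *For $F=f(\Sigma)$,*
$$\partial_B\langle F\rangle=\langle\mathcal G_Bf\rangle+\lambda\big\langle Bb\cdot\nabla F-F\operatorname{tr}(B\Sigma)\big\rangle.\tag{2.2}$$
*Also $\partial_B\big(-\int u\log u\big)=\int u\operatorname{tr}(B\Sigma)$.*

*Proof.* Put $v=y+b$, so that $\nabla v=\Sigma$. Differentiating the convolution gives $\partial_Bu=-\operatorname{div}(uBv)$. Let $\mathcal D=\partial_B+Bv\cdot\nabla$. Then
$$\partial_B\int uG=\int u\,\mathcal DG,\qquad \mathcal D\log u=-\operatorname{tr}(B\Sigma).$$
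This proves the last assertion.

Write $\Delta_B=\sum B_{ij}\partial_i\partial_j$. We commute $\mathcal D$ with $\nabla$ twice, using the symmetry of the derivatives of $\log u$:
$$\mathcal Db=-\nabla\operatorname{tr}(B\Sigma)-\Sigma Bb,$$
$$\mathcal D\Sigma=-(\Delta_B+Bb\cdot\nabla)\Sigma+B\Sigma+\Sigma B-2\Sigma B\Sigma.$$
By the chain rule, $\mathcal DF=-(\Delta_B+Bb\cdot\nabla)F+\mathcal G_Bf$. Now take $G=u^\lambda F$ and use $\langle\Delta_BF\rangle=-q\langle Bb\cdot\nabla F\rangle$. ∎

Convexity will come from the following identity for symmetric $A$:
$$\mathcal G_A\operatorname{tr}(A\Sigma)-\mathcal G_{\rm Id}\operatorname{tr}(A^2\Sigma)=2\operatorname{tr}(A^2\Sigma^2)-2\operatorname{tr}(A\Sigma A\Sigma)=\|[A,\Sigma]\|^2.\tag{2.3}$$

### 2.4. Energies

For each integer $j\ge0$, fix a Borel partition $\mathcal P_j$ of $Q$ whose cells contain a ball of radius $e^{-j}/2$ and lie in a ball of radius $e^{-j}$. For $0<\lambda\le1$ put
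$$S_j(m)=\sum_{I\in\mathcal P_j}m(I)^{1+\lambda},\qquad\mathcal E_\delta(m)=\sum_{j\ge0}e^{\lambda\delta j}S_j(m).$$
A ball of radius $2e^{-j}$ meets boundedly many cells. Hence moving mass by at most $2e^{-j}$ changes $S_j$ by a bounded factor. For the same reason, $S_j(m)\le C\liminf S_j(m_n)$ when $m_n\to m$ weakly.

## 3. Main theorems and proofs

### 3.1. The main technical statements

**Theorem 3.1.1** (Contraction of energy). *Let $\mathcal K,\mu_0$ be as in Theorem 1.1.3, and let $0<\delta_0<1$. There are $\lambda\in(0,1]$, $\theta\in(0,1)$, $C$, and a polynomial $w$ with nonnegative coefficients, $w(0)=0$ and $w(1)=1$, with the following property. For all $\mu$ near $\mu_0$, all $\delta\in[\delta_0,d-\delta_0]$ and all probability measures $m$, the operator $\bar P=w(P)$ satisfies*
$$\mathcal E_\delta(\bar P^nm)\le C\theta^n\mathcal E_\delta(m)+C\qquad(n\ge0).$$

**Theorem 3.1.2** (Spectral gap). *Let $\mu_0\in\mathrm{Prob}(\mathcal K)$ be conservative and uniformly expanding in dimension $d-1$. There are $C,c_0>0$ such that for all $\mu$ near $\mu_0$, the measures $P^n\mathrm{vol}$ converge to a stationary measure $\nu_\mu$, and*
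$$\|P^n\phi-\nu_\mu(\phi)\|_{L^2(\mathrm{vol})}\le Ce^{-c_0n}\|\phi\|_{\rm Lip}.$$
*In particular, $\mathrm{vol}$ is ergodic for $\mu_0$.*

Theorem 3.1.1 is proved in §§4–5, Theorem 3.1.2 in §6, and Theorem 1.1.6 in §7.

### 3.2. Proof of Theorem 1.1.3 assuming Theorems 3.1.1 and 3.1.2

**3.2.1. Choice of constants.** Take $\alpha,\tau$ from Lemma 2.2.1(b) and $c_0$ from Theorem 3.1.2. Let $L_0\ge1$ bound $\ell$ on $\mathcal K$. Fix $\delta_0<\min(\alpha,c_0/8L_0)$ and apply Theorem 3.1.1. Put
$$L=L_0\deg w,\qquad\eta=\frac{\log(1/\theta)}{2L\lambda}.$$

We have $\mathcal E_{d-\delta_0}(\mathrm{vol})<\infty$ and $\bar P^n\mathrm{vol}\to\nu_\mu$. Therefore $S_j(\nu_\mu)\le Ce^{-\lambda(d-\delta_0)j}$. A compact piece of a $C^1$ hypersurface meets $O(e^{(d-1)j})$ cells of $\mathcal P_j$. By Hölder's inequality, $\nu_\mu$ gives such a piece measure zero. In particular, $\nu_\mu$ has no atoms.

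**Lemma 3.2.2** (Dimension increment). *Let $\delta_0\le\delta<\delta'\le\min(\delta+\eta,d-\delta_0)$. Suppose $S_j(m)\le C_1e^{-\lambda\delta j}$ for all $j\le k$, and put $n=\lfloor k/2L\rfloor$. Then $S_j(\bar P^nm)\le C_2e^{-\lambda\delta'j}$ for all $j\le k/2$, where $C_2$ does not depend on $m$ or $k$.*

*Proof.* Obtain $m'$ by spreading the mass of $m$ uniformly over each cell of $\mathcal P_k$. Then $S_j(m')\le CS_j(m)$ for $j\le k$, and $S_j(m')\le Ce^{-\lambda d(j-k)}S_k(m)$ for $j>k$. Thus $\mathcal E_{\delta'}(m')\le Ce^{\lambda\eta k}$. Theorem 3.1.1 and the choice of $\eta$ give $\mathcal E_{\delta'}(\bar P^nm')\le C$. Finally, $\bar P^nm$ is obtained from $\bar P^nm'$ by moving mass by at most $2e^{Ln-k}\le2e^{-k/2}$. ∎

**3.2.3. Proof of (i).** Given $m$ and $n$, put
$$\rho=\tau^{n/2\alpha},\qquad\omega=\sup_xm(B(x,\rho)),\qquad k=\lfloor\min(\alpha^{-1}\log(1/\omega),\,c_1n)\rfloor,$$
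where $c_1>0$ is a small constant. It suffices to bound the error by $Ce^{-ck}\|\phi\|_{\rm Lip}$. We may assume that $k$ is large.

Let $n'\ge n/2$ and $m'=P^{n'}m$. Treat pairs of points at distance less than $\rho$ separately, and apply Lemma 2.2.1(b) to the others. For $j\le k$ this gives
$$\sum_{I\in\mathcal P_j}m'(I)^2\le\int(m\times m)\{d_Q(gx,gy)\le2e^{-j}\}\,d\mu^{(n')}(g)\le\omega+Ce^{-\alpha j}\le Ce^{-\alpha j}.$$
By Jensen's inequality, $S_j(m')\le Ce^{-\lambda\alpha j}$ for $j\le k$.

Apply Lemma 3.2.2 a bounded number $K$ of times. We get $n_1\le k$, depending only on $k$, such that
$$S_{k_1}(\bar P^{n_1}m')\le Ce^{-\lambda(d-\delta_0)k_1},\qquad k_1=\lfloor2^{-K}k\rfloor.$$
The polynomial $w^{n_1}$ has degree $O(k)$, so one of its coefficients, say the $i$-th, is at least $1/(Ck)$. Hence $m''=P^im'$ satisfies $m''\le Ck\,\bar P^{n_1}m'$. It follows that the cells $I\in\mathcal P_{k_1}$ with $m''(I)>e^{-(d-2\delta_0)k_1}$ have total $m''$-mass at most $Ck^2e^{-\lambda\delta_0k_1}$.

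Put $n_2=\lfloor k_1/2L_0\rfloor$. Since $i$ does not depend on $n'$, we may take $n'=n-i-n_2$, which is at least $n/2$ if $c_1$ is small. Let $\psi=P^{n_2}\phi-\nu_\mu(\phi)$. Then the error equals $|m''(\psi)|$, and $\mathrm{Lip}\,\psi\le e^{k_1/2}\mathrm{Lip}\,\phi$.

On the heavy cells just described, use $|\psi|\le2\|\phi\|_\infty$. On each of the other cells, compare $\psi$ with its volume average and use Theorem 3.1.2. This gives
$$|m''(\psi)|\le C\|\phi\|_{\rm Lip}\big(k^2e^{-\lambda\delta_0k_1}+e^{-k_1/2}+e^{2\delta_0k_1-c_0n_2}\big).$$
By the choice of $\delta_0$, each term is exponentially small in $k$. This proves (i).

Letting $n\to\infty$ in (i), we obtain
$$\limsup_n|P^nm(\phi)-\nu_\mu(\phi)|\le C\|\phi\|_{\rm Lip}\Big(\max_ym(\{y\})\Big)^c.\tag{3.1}$$
In particular, $\nu_\mu$ is the only non-atomic stationary measure.

**3.2.4. Proof of (ii).** Let $x$ have infinite orbit, and put $m_K=\frac1K\sum_{k<K}P^k\delta_x$.

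The operator $f\mapsto\int f\circ g^{-1}d\mu$ is a contraction of $\ell^2(Q)$, and it describes the evolution of atoms. By the mean ergodic theorem, the functions $y\mapsto m_K(\{y\})$ converge in $\ell^2(Q)$ to a fixed vector $f\geq0$. Suppose $f\ne0$. Then the finite set where $f$ is maximal is invariant under $\operatorname{supp}\mu$. It is reached from $x$, so it contains $x$, which is impossible. Thus $f=0$, and (3.1) implies that $m_K\to\nu_\mu$.

Now let $\pi_k(y)$ be the mass of the largest atom of $P^k\delta_y$. The functions $\pi_k$ are upper semicontinuous, and they satisfy $\pi_{k+1}\le\pi_k$ and $\pi_{k+1}\le P\pi_k$. So their limit $\pi$ is upper semicontinuous and satisfies $\pi\le P\pi$. Therefore
$$\pi(x)\le\limsup_K m_K(\pi)\le\nu_\mu(\pi).$$

For fixed $g,g'$, the set where $gy=g'y$ and $D_yg\ne D_yg'$ is covered by countably many $C^1$ hypersurfaces. It is therefore $\nu_\mu$-null, and
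$$\int\pi_k^2\,d\nu_\mu\le\iint\mu^{(k)}\{g:D_yg=D_yg'\}\,d\mu^{(k)}(g')\,d\nu_\mu(y).$$
Given $y$ and $g'$, choose a unit vector $v$ with $|\hat D_yg'\,v|\le1$. Lemma 2.2.1(b) then bounds the integrand by $C\tau^k$. Hence $\pi(x)=0$. Apply (3.1) to $m=P^k\delta_x$ and let $k\to\infty$. ∎

### 3.3. Proof of Theorem 1.1.2 assuming Theorem 1.1.6

Let $\nu$ be ergodic and stationary. If $\nu$ has atoms, those of maximal mass form a finite invariant set, and $\nu$ is uniform on a finite orbit.

Suppose $\nu$ has no atoms. Uniform expansion gives $\chi(V)>0$ for every proper nonzero invariant subbundle, and $\chi(TQ)=0$. By Theorem 1.1.6, $\nu$ is invariant.

Choose one $N$ that works in Definition 1.1.1 for all dimensions. Let $\mu_0$ be the normalized restriction of $\mu^{(N)}$ to a large compact set. Since $|J(g,W)|\le d\,\ell(g)$, the measure $\mu_0$ is still uniformly expanding. Both $\nu$ and $\mathrm{vol}$ are non-atomic and $\mu_0$-stationary, so they coincide by Theorem 1.1.3. ∎

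## 4. Almost harmonic metrics

For a continuous metric $\sigma$, write $A_g(x)=\log_{\sigma(x)}(g^*\sigma)(x)$. Thus $|D_xg\,v|_\sigma=|e^{A_g(x)}v|_\sigma$.

**Proposition 4.1.** *Let $\mu_0$ be as in Theorem 1.1.3. There are $a,\kappa>0$ and a polynomial $w$ as in Theorem 3.1.1 with the following property. For every $\epsilon>0$ there is a continuous metric $\sigma$ with volume $\mathrm{vol}$ such that, for $g$ of law $w(\mu_0)$ and at every point of $Q$,*
$$\operatorname{tr}A_g=0,\qquad\|A_g\|\le a,\qquad\|\mathbb EA_g\|\le\epsilon,\qquad\mathbb E\|[A_g,\Xi]\|^2\ge\kappa\|\Xi^\circ\|^2\tag{4.1}$$
*for all symmetric $\Xi$.*

*Proof.* **Choice of constants.** Take $\mu_1=\mu_0^{(N)}$ with $\int J(g,W)\,d\mu_1\ge c>0$ for all proper nonzero $W$. Let $\ell_1$ bound $\operatorname{dist}(\sigma_0,g^*\sigma_0)$ on its support. Put $R=\sqrt d\,\ell_1^2/c$, choose $n$ with $nc\ge4\sqrt dR$, and put $a=2R+n\ell_1$. For a small $\eta\in(0,n^{-2})$, define
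$$w(\mu_0)=(1-\eta)\mu_1+\frac\eta n\sum_{j=1}^n\mu_1^{(j)}.$$
Under this law $\mathbb EJ(g,W)\ge c$. Also $\ell_g=\operatorname{dist}(\sigma_0,g^*\sigma_0)$ satisfies $\mathbb E\ell_g^2\le2\ell_1^2$.

**The metric.** Fix a small $\epsilon'>0$. Send a metric $\sigma$ to the pointwise barycenter of the random metric that equals $g^*\sigma$ with probability $1-\epsilon'$ and $\sigma_0$ otherwise. By (2.1), this map is a strict contraction of the complete space of continuous metrics with volume $\mathrm{vol}$. Its fixed point $\sigma$ satisfies
$$(1-\epsilon')\,\mathbb EA_g=-\epsilon'\log_\sigma\sigma_0.\tag{4.2}$$

**A uniform bound.** We claim that $\operatorname{dist}(\sigma,\sigma_0)\le R$ everywhere. Work at a point where this distance attains its maximum $\rho>0$. Put $T_0=\log_\sigma\sigma_0$ and $T_g=\log_\sigma g^*\sigma_0$. Since $\log_\sigma$ is $1$-Lipschitz, $\|A_g-T_g\|\le\rho$ and $\|T_g-T_0\|\le\ell_g$. Hence
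$$\rho^2\ge\|T_g\|^2-2\operatorname{tr}(A_gT_0)-\ell_g^2.$$
By (4.2), $\mathbb E\operatorname{tr}(A_gT_0)\le0$. Using $\|T_g\|^2\ge2\rho\|T_g\|-\rho^2$, we get
$$\rho\,(\mathbb E\|T_g\|-\rho)\le\ell_1^2.\tag{4.3}$$

Let $\beta_1\le\dots\le\beta_d$ be the eigenvalues of $\log_{\sigma_0}\sigma$, and let $W_k$ be spanned by the first $k$ vectors of an eigenbasis. Consider
$$f(z)=\rho^{-1}\sum_{k<d}(\beta_{k+1}-\beta_k)\big(j_{W_k}(z)-j_{W_k}(\sigma_0)\big).$$
On traceless directions, its differential is $A\mapsto-\rho^{-1}\operatorname{tr}(AB_z)$, where $B_z$ is $z$-symmetric with eigenvalues $\beta_k$. So $f$ is $1$-Lipschitz on inner products with the given volume form. Summation by parts gives $f(\sigma)=-\rho$. Therefore
$$\mathbb E\|T_g\|-\rho\ge\mathbb Ef(g^*\sigma_0)\ge c(\beta_d-\beta_1)/\rho\ge c/\sqrt d.$$
With (4.3), this proves the claim.

The first three assertions of (4.1) follow once $\epsilon'$ is small. We fix $\eta$ small enough that, for all small $\epsilon'$, we also have $\|\int A_g\,d\mu_1\|\le c/(4\sqrt d)$ everywhere.

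**Commutators.** Fix $x$ and a traceless symmetric $\Xi$ of norm one. Two consecutive eigenvalues of $\Xi$ differ by at least $d^{-3/2}$. Let $\Pi$ be the spectral projection below this gap, with image $W$. Then $\|[A,\Pi]\|\le d^{3/2}\|[A,\Xi]\|$ for every $A$.

Let $g_j$ be the position at time $j$ of the $\mu_1$-walk on the group. Put $p_j=(g_j^*\sigma)(x)$, so that $\operatorname{dist}(p_0,p_j)\le a$ for $j\le n$. The smooth function
$$(p,p')\mapsto j_W(p')-j_W(p)-\operatorname{tr}(\Pi_W^p\log_pp')$$
vanishes when $W$ and $\ker\Pi$ are orthogonal for both $p$ and $p'$. Replacing $A_{g_j}$ by its block diagonal part shows that $p_j$ is within $C\|[A_{g_j},\Pi]\|$ of such an inner product. Here $C$ depends only on $a$ and $d$.

Given $g_j$, the conditional mean of $\log_{p_j}p_{j+1}$ is the pullback of $\int A_g(g_jx)\,d\mu_1(g)$. Its norm is at most $c/(4\sqrt d)$. Summing over $j$, we obtain
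$$\frac{nc}2\le nc-2\sqrt dR\le\mathbb E\big[j_W(p_n)-j_W(p_0)\big]\le\frac{nc}4+C\sum_{j=1}^n\mathbb E\|[A_{g_j},\Pi]\|.$$
Since $w(\mu_0)\ge\frac\eta n\sum_j\mu_1^{(j)}$, the last assertion of (4.1) follows, with $\kappa$ independent of $\epsilon'$. ∎

## 5. Contraction of energy

**Outline of section.** We prove a contraction estimate for random linear maps in §5.1, and transfer it to $Q$ in §5.2.

### 5.1. The linear estimate

For a compactly supported finite measure $m$ on $\mathbb R^d$, put
$$\mathcal F(m)=\int_{-\infty}^\infty e^{\lambda\delta t}\,\|(e^t)_*m*\gamma\|_q^q\,dt,\qquad q=1+\lambda.$$

**Proposition 5.1.1.** *Given $a,\kappa,\delta_0>0$, there is $\lambda\in(0,1)$ with the following property. If a random symmetric matrix $A$ satisfies (4.1) with $\epsilon=\lambda^2$, then for all $\delta\in[\delta_0,d-\delta_0]$ and all $m$,*
$$\mathbb E\,\mathcal F(e^Am)\le(1-\lambda^3)\mathcal F(m).$$

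*Proof.* Suppose there is a sequence of counterexamples with $\lambda\to0$. We may assume that $\mathcal F(m)=1$ and $\delta/d\to\beta\in(0,1)$. Implied constants below depend only on $a$ and $d$.

Use the notation of §2.3 for the measure $e^{t+sA}m$, and put
$$\mathbf M_s(F)=\int e^{\lambda\delta t}\langle F\rangle_{t,s}\,dt,\qquad 0\le s\le1.$$
Note that $\mathbf M_0$ does not depend on $A$. By (2.2),
$$\tfrac d{ds}\mathbf M_s(1)=-\lambda\mathbf M_s(\operatorname{tr}A\Sigma).$$
Lemma 2.3.2 gives $\mathbf M_s(1)=1+O(\lambda)$. It also bounds all moments of $b$, $\Sigma$ and $\nabla\Sigma$ under $\mathbf M_s$.

Take $B=\mathrm{Id}$ in (2.2) and integrate by parts in $t$. There are no boundary terms, since the integrand and its derivative are integrable. For the functions $F=f(\Sigma)$ used below, we get
$$\mathbf M_s(\mathcal G_{\rm Id}f)=\lambda\,\mathbf M_s\big(F(\operatorname{tr}\Sigma-\delta)-b\cdot\nabla F\big)=O_f(\lambda).\tag{5.1}$$
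The choices $f=1$ and $f=\operatorname{tr}\Sigma$ give
$$\mathbf M_s(\operatorname{tr}\Sigma)=\delta+O(\lambda),\qquad\mathbf M_s(\operatorname{tr}\Sigma^2)=\delta+O(\lambda).\tag{5.2}$$

Now combine (2.2) for $B=A$ and $f=\operatorname{tr}A\Sigma$, (5.1) for $f=\operatorname{tr}A^2\Sigma$, and (2.3). The result is
$$\tfrac d{ds}\mathbf M_s(\operatorname{tr}A\Sigma)=\mathbf M_s\big(\|[A,\Sigma]\|^2\big)+\lambda\mathbf M_s(H)+O\big(\lambda\,\mathbf M_s(|\nabla\Sigma|^2)^{1/2}\big),\tag{5.3}$$
where
$$H=(\operatorname{tr}\Sigma-\delta)\operatorname{tr}(A^2\Sigma)-(\operatorname{tr}A\Sigma)^2.$$
By assumption, $\mathbb E\mathbf M_1(1)>1-\lambda^3$ and $\|\mathbb EA\|\le\lambda^2$. Taylor's formula therefore gives
$$\mathbb E\int_0^1(1-s)\,\tfrac d{ds}\mathbf M_s(\operatorname{tr}A\Sigma)\,ds\le C\lambda^2.\tag{5.4}$$

**Step 1: $\Sigma$ is almost scalar at $s=0$.** By (5.3) and (5.4),
$$\mathbb E\int_0^1(1-s)\mathbf M_s(\|[A,\Sigma]\|^2)\,ds=O(\lambda).$$
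By (2.2), the function $s\mapsto\mathbb E\mathbf M_s(\|[A,\Sigma]\|^2)$ is uniformly Lipschitz. So its value at $s=0$ tends to zero. Then (4.1) gives $\mathbf M_0(\|\Sigma^\circ\|^2)\to0$.

**Step 2: the scalar is $0$ or $1$.** For $f=\|\Sigma^\circ\|^2$ we have
$$\mathcal G_{\rm Id}f=2|\nabla\Sigma^\circ|^2+4\operatorname{tr}\big(\Sigma^\circ(\Sigma-\Sigma^2)\big).$$
The tensor $\nabla\Sigma$ is fully symmetric. Since $d\geq2$, a symmetric tensor of the form $T_{ijk}=t_i\delta_{jk}$ must vanish: for $j\ne i$ we have $t_i=T_{ijj}=T_{jij}=0$. Hence $|\nabla\Sigma|\le C|\nabla\Sigma^\circ|$, and (5.1) gives
$$\mathbf M_s(|\nabla\Sigma|^2)\le C\,\mathbf M_s(\|\Sigma^\circ\|^2)^{1/2}+C\lambda.\tag{5.5}$$

For $f=\operatorname{tr}(\Sigma^2/2-\Sigma^3/3)$ we have
$$\mathcal G_{\rm Id}f=2\|\Sigma-\Sigma^2\|^2+\sum_i\operatorname{tr}\big((1-2\Sigma)(\partial_i\Sigma)^2\big).$$
By (5.1), (5.5) and the Cauchy–Schwarz inequality, $\mathbf M_0(\|\Sigma-\Sigma^2\|^2)\to0$. In view of Step 1 and (5.2), the law of $\Sigma$ under $\mathbf M_0$ converges to the law $\mathcal L$ that gives mass $1-\beta$ to $0$ and mass $\beta$ to $\mathrm{Id}$.

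**Step 3: the same holds for every $s$ and $A$.** Let $f=e^{-M\operatorname{tr}\Sigma}$ with $M>0$, and let $B=A+a\,\mathrm{Id}$, so that $0\le B\le2a$. Since $f$ is convex,
$$\mathcal G_Bf\ge-4aM\,f\operatorname{tr}\Sigma.$$
By (5.1), $\mathbf M_s(\mathcal G_Af)=\mathbf M_s(\mathcal G_Bf)+O_M(\lambda)$. Letting the parameter decrease at rate $4a$ and using (2.2), we obtain
$$\tfrac d{ds}\mathbf M_s\big(\exp(-Me^{-4as}\operatorname{tr}\Sigma)\big)\ge-O_M(\lambda).$$

Consider any limit of the laws of $\Sigma$ under $\mathbf M_s$, along arbitrary choices of $s$ and $A$. Integrating the last inequality and letting $M\to\infty$ shows that the limit gives mass at least $1-\beta$ to $0$. By (5.2), the integral of $\|\Sigma-\mathrm{Id}\|^2$ over $\{\Sigma\ne0\}$ for this law is at most $d\beta-2d\beta+d\beta=0$. So the limit is $\mathcal L$.

**Step 4: contradiction.** By Step 3, (5.5) and the moment bounds, uniformly in $s$ and $A$,
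$$\mathbf M_s(|\nabla\Sigma|^2)\to0,\qquad\mathbf M_s(H)=d\beta(1-\beta)\|A\|^2+o(1).$$
The last condition in (4.1) gives $\mathbb E\|A\|^2\ge\kappa/4$. So by (5.3), the left side of (5.4) is at least $\lambda\big(d\beta(1-\beta)\kappa/8-o(1)\big)$. This contradicts (5.4). ∎

### 5.2. Proof of Theorem 3.1.1

**5.2.1. Setup.** Take $w,a,\kappa$ from Proposition 4.1. Then take $\lambda$ from Proposition 5.1.1, and finally $\sigma$ from Proposition 4.1 with $\epsilon=\lambda^2$. Regard $\gamma$ as a function of the radius. For a measure $m$ on $Q$ put
$$u^m_t(y)=\int\gamma\big(e^td_\sigma(x,y)\big)\,dm(x),\qquad\mathcal F(m)=\int_0^\infty e^{\lambda\delta t}e^{dt}\|u^m_t\|_{L^q(\mathrm{vol})}^q\,dt.$$
The same formula on $\mathbb R^d$, with $t$ ranging over $\mathbb R$, gives the functional of §5.1.

The functional $\mathcal F$ is convex. By Gaussian decay, $e^{dt}\|u_t^m\|_q^q$ is comparable to $S_{\lfloor t\rfloor}(m)$, so $\mathcal F$ is comparable to $\mathcal E_\delta$. It therefore suffices to prove, for probability measures $m$ and some $\theta<1$, that
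$$\mathcal F(\bar Pm)\le\theta\mathcal F(m)+C.\tag{5.6}$$
We use two facts. Both are uniform in $\delta\in[\delta_0,d-\delta_0]$.

*(a) Localization.* Let $\zeta_i\ge0$ be finitely many continuous functions with $\sum\zeta_i^q=1$, and let $\epsilon>0$. Then each of $\mathcal F(m)$ and $\sum\mathcal F(\zeta_im)$ is at most $e^\epsilon$ times the other, plus a constant. The constant is uniform over equicontinuous families.

Indeed, if $\omega$ is a modulus of continuity of the $\zeta_i$, then
$$|u_t^{\zeta_im}-\zeta_iu_t^m|\le\omega(e^{-t/2})\,u_t^m+\gamma(e^{t/2}).$$
Also $\|u^m_t\|_q\ge e^{-dt}/C$. So $\sum\|u_t^{\zeta_im}\|_q^q=(1+o(1))\|u_t^m\|_q^q$ as $t\to\infty$, uniformly in $m$.

*(b) Change of variables.* Let $\Theta$ be an $e^\epsilon$-bi-Lipschitz homeomorphism between open subsets of $(Q,d_\sigma)$ or $\mathbb R^d$. Let $m$ have mass at most one and be supported in a fixed compact subset of the domain. Then
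$$\mathcal F(\Theta m)\le e^{3d\epsilon}\mathcal F(m)+C.$$

Indeed, on the domain we have $u_t^{\Theta m}\circ\Theta\le u^m_{t-\epsilon}$, and the Jacobian of $\Theta$ is at most $e^{d\epsilon}$. Points outside the image, and times $t\le\epsilon$, contribute a bounded amount.

**5.2.2. The unperturbed walk.** Fix a small $\epsilon>0$. Cover $Q$ by small balls $U_i$ with centers $x_i$ and exponential charts $\psi_i\colon U_i\to(T_{x_i}Q,\sigma)$. The support of $w(\mu_0)$ is compact in $\mathrm{Diff}^1(Q)$. So we can arrange that $\psi_i$, and the maps
$$e^{A_g(x_i)}\circ\psi_i\circ g^{-1}\colon gU_i\to T_{x_i}Q$$
for $g$ in this support, are all $e^\epsilon$-bi-Lipschitz.

Choose $\zeta_i$ as in (a), compactly supported in $U_i$, and put $m_i=\psi_i(\zeta_im)$. Apply (a) to the functions $\zeta_i\circ g^{-1}$ and to the $\zeta_i$, and then apply (b). This gives
$$\mathcal F(gm)\le e^{4d\epsilon}\sum_i\mathcal F(e^{A_g(x_i)}m_i)+C,\qquad\sum_i\mathcal F(m_i)\le e^{4d\epsilon}\mathcal F(m)+C.$$
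By Proposition 5.1.1,
$$\mathbb E\,\mathcal F(gm)\le e^{8d\epsilon}(1-\lambda^3)\mathcal F(m)+C.$$
Fix $\epsilon$ so that this factor is less than one.

**5.2.3. Perturbations.** For $\mu$ near $\mu_0$, couple $g$ of law $w(\mu_0)$ with an element $hg$ of law $w(\mu)$. We can do this so that $h$ lies in a fixed compact set and is $C^1$-close to the identity with probability close to one.

Let $e^{\epsilon(h)}$ be the bi-Lipschitz constant of $h$ for $d_\sigma$. By (b),
$$\mathcal F(hgm)\le e^{3d\epsilon(h)}\mathcal F(gm)+C,\qquad\mathcal F(gm)\le C\mathcal F(m)+C.$$
Since $\mathbb E(e^{3d\epsilon(h)}-1)\to0$ as $\mu\to\mu_0$, the contraction persists for $\mathbb E\,\mathcal F(hgm)$. Convexity of $\mathcal F$ gives (5.6). ∎

## 6. The spectral gap

**Outline of section.** We prove Theorem 3.1.2. The Lasota–Yorke inequality (6.3) is a $C^1$ version of the one in [DD]. The additional ingredient is Lemma 6.2.1, which shows that unimodular eigenfunctions lie in $H^1$.

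### 6.1. A Lasota–Yorke inequality

**6.1.1. Setup.** Let $P_0$ be the operator associated with $\mu_0$, and take $\alpha,\tau$ from Lemma 2.2.1(a). Put
$$a_r(\phi)=r^{-d}\iint_{d_Q(x,y)<r}|\phi(x)-\phi(y)|^2,\qquad\|\phi\|^2=\|\phi\|_2^2+\int_0^1a_r(\phi)\,r^{-1-\alpha}dr.$$
This is a norm on $H=H^{\alpha/2}(Q)$. The space $H$ contains the Lipschitz functions and embeds compactly in $L^2$. On $\mathbb R^d$, Plancherel's theorem shows that $a_r(\phi)$ is comparable to $\int\min(1,r^2|\xi|^2)|\hat\phi|^2$.

Fix $n$, and let $g$ range over $\operatorname{supp}\mu_0^{(n)}\cup\{\mathrm{id}\}$. Cover $Q$ by balls $U_i$, with centers $x_i$ and exponential charts $\psi_i$, so small that each $D_{x_i}g\circ\psi_i\circ g^{-1}$ is $2$-bi-Lipschitz on $gU_i$. Choose Lipschitz functions $\zeta_i$, compactly supported in $U_i$, with $\sum\zeta_i^2=1$. Put
$$\phi_{i,g}=(\zeta_i\cdot\phi\circ g)\circ\psi_i^{-1},\qquad L_{i,g}=\big((D_{x_i}g)^{-1}\big)^*.$$

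We write $U\approx U'$ if each side is at most $K$ times the other plus the indicated error, where **$K$ does not depend on $n$**. For $r$ less than some $r_n>0$, we claim that
$$a_r(\phi)\approx\sum_i\int\min\big(1,r^2|L_{i,g}\xi|^2\big)\,|\hat\phi_{i,g}(\xi)|^2d\xi,\qquad\text{with error }C_nr^2\|\phi\|_2^2.\tag{6.1}$$
To see this, apply the identity
$$\sum_i|\zeta_i\phi(x)-\zeta_i\phi(y)|^2=|\phi(x)-\phi(y)|^2+\operatorname{Re}\big(\phi(x)\overline{\phi(y)}\big)\sum_i|\zeta_i(x)-\zeta_i(y)|^2$$
with $\zeta_i\circ g^{-1}$ in place of $\zeta_i$. Transport each piece by the $2$-bi-Lipschitz map above, and use Plancherel's theorem and $|\det Dg|=1$.

Integrating (6.1) in $r$ gives
$$\|\phi\|^2\approx\sum_i\int|L_{i,g}\xi|^\alpha|\hat\phi_{i,g}(\xi)|^2d\xi,\qquad\text{with error }C_n\|\phi\|_2^2.\tag{6.2}$$

**6.1.2. The inequality.** Let $g$ have law $\mu_0^{(n)}$, and let $\varphi$ be a random function, possibly correlated with $g$. By the Cauchy–Schwarz inequality and Lemma 2.2.1(a),
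$$|\xi|^\alpha\,|\mathbb E\hat\varphi_{i,g}(\xi)|^2\le C\tau^n\,\mathbb E\big[|L_{i,g}\xi|^\alpha|\hat\varphi_{i,g}(\xi)|^2\big].$$
Apply (6.2) with the identity map on the left and with $g$ on the right. We obtain
$$\|\mathbb E(\varphi\circ g)\|^2\le C\tau^n\,\mathbb E\|\varphi\|^2+C_n\,\mathbb E\|\varphi\|_2^2,\tag{6.3}$$
where $C$ is independent of $n$.

In particular, $\|P_0^N\phi\|\le\frac12\|\phi\|+C\|\phi\|_2$ for some $N$. Also, $P_0$ is bounded on $H$ and is a contraction of $L^2$. The theorem of Ionescu Tulcea and Marinescu [IM] now applies. It says that the eigenfunctions of $P_0$ in $H$ with unimodular eigenvalues span a finite-dimensional space, and that $P_0^n$ decays exponentially on a closed invariant complement.

### 6.2. Unimodular eigenfunctions

**Lemma 6.2.1.** *If $\phi\in H$ and $P_0\phi=z\phi$ with $|z|=1$, then $\phi$ is constant.*

*Proof.* By strict convexity of $L^2$, we have $\phi\circ g=z^n\phi$ for $\mu_0^{(n)}$-a.e. $g$. The truncations $\phi\min(1,T/|\phi|)$ lie in $H$ and satisfy the same equation, so we may assume that $\phi$ is bounded. All powers of $\phi$ then lie in the finite-dimensional space above. Hence $\phi$ satisfies a polynomial equation and takes finitely many values.

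Given $M>1$, choose $n$ so that for all $i$ and $\xi$ we have $|L_{i,g}\xi|\ge M|\xi|$ with $\mu_0^{(n)}$-probability at least $1/2$. This is possible by Lemma 2.2.1(a). Note that $|\hat\phi_{i,g}|=|\hat\phi_{i,\rm id}|$. Average (6.1) over $g$ at scale $r$, and compare with (6.1) for the identity map at scale $Mr$. For small $r$ this gives
$$a_{Mr}(\phi)\le2K^2a_r(\phi)+C_Mr^2.$$
The factor $2K^2$ does not depend on $M$, so we can choose $M$ with $M^\alpha\ge4K^2$. Iterating,
$$a_r(\phi)\le(2K^2)^ja_{r/M^j}(\phi)+C_M'r^2\qquad(j\ge1).$$
Since $\phi\in H$, we have $a_r(\phi)=O(r^\alpha)$. So the first term tends to zero as $j\to\infty$, and $a_r(\phi)=O(r^2)$.

By (6.1), $\phi\in H^1(Q)$. An $H^1$ function with finitely many values on a connected manifold is constant. ∎

### 6.3. Proof of Theorem 3.1.2

Put $[\phi]=\|\phi-\mathrm{vol}(\phi)\|$ and $[\phi]_2=\|\phi-\mathrm{vol}(\phi)\|_2$. By §6.1.2 and Lemma 6.2.1, we have $[P_0^n\phi]\le Ce^{-cn}[\phi]$. We extend this to nearby $\mu$ by the usual perturbation argument; compare [KL].

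Couple $\mu_0^{(N)}$ and $\mu^{(N)}$ as in §5.2.3, and put $\varphi=\phi\circ h$. When $\mu$ is close enough to $\mu_0$, depending on $N$, we have $\mathbb E\|\varphi\|^2\le C\|\phi\|^2$ with $C$ independent of $N$. So (6.3) provides one $N$ such that
$$[P^N\phi]\le\tfrac12[\phi]+C[\phi]_2$$
for all $\mu$ near $\mu_0$. Hence
$$[P^{jN}\phi]\le2^{-j}[\phi]+C\sum_{i<j}2^{i+1-j}[P^{iN}\phi]_2.$$
For $\mu=\mu_0$ and a fixed large $j$, the right side is at most $[\phi]/4$.

For fixed $n$, the operators $P^n$ converge strongly to $P_0^n$ on $L^2$ as $\mu\to\mu_0$. The convergence is uniform on the unit ball of $H$, by compactness. So $[P^{jN}\phi]\le[\phi]/2$ for $\mu$ near $\mu_0$, and $[P^n\phi]\le Ce^{-c_0n}[\phi]$.

Finally, $|\mathrm{vol}(P\psi)-\mathrm{vol}(\psi)|\le C[\psi]_2$ for every $\psi$. Therefore $\mathrm{vol}(P^n\phi)$ converges at the same rate. Its limit defines the stationary measure $\nu_\mu$. ∎

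## 7. Furstenberg entropy

**Outline of section.** We prove Theorem 1.1.6. We first bound the entropy in terms of a barycenter of metrics, using the case $\lambda=0$ of §2.3. We then study this barycenter for long words.

The theorem does not depend on the background metric. We take $\sigma_0$ to be induced by a smooth embedding $F\colon Q\to\mathbb R^D$.

### 7.1. Gaussian channels

For a probability measure $m$ and a bounded Borel map $G$ into a Euclidean space, let $I(m,G)$ be the mutual information $I(X;G(X)+Z)$. Here $X$ has law $m$, and $Z$ is an independent standard Gaussian.

**Lemma 7.1.1.** *Let $G,G'$ take values in $\mathbb R^D,\mathbb R^{D'}$. Suppose $|G'(x)-G'(y)|\le K|G(x)-G(y)|$ for $x,y$ in a set of full measure. Then:*

*(a) $I(m,G')\le I(m,(G,G'))\le I(m,G)+\frac{D'}2\log(1+K^2D/D')$.*

*(b) If $D'=D$ and $K\le1/2$, then $I(m,G+G')\le I(m,G)+2DK$.*

*Proof.* Let $Y=G(X)+Z$. Using two conditionally independent copies of $X$, we get
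$$\mathbb E\operatorname{tr}\operatorname{Cov}(G'(X)\mid Y)\le K^2\,\mathbb E\operatorname{tr}\operatorname{Cov}(G(X)\mid Y)\le K^2D.$$
Part (a) follows from the chain rule, since Gaussians maximize entropy for a given variance.

For (b), observe the three maps $G$, $\sqrt{K/(1-K)}\,G$ and $G'/\sqrt K$ with independent noises. The first two observations yield $G(X)$ with noise of variance $1-K$. The third yields $G'(X)$ with noise of variance $K$. Their sum is $(G+G')(X)$ with standard noise. By (a), the last two observations add at most $3KD/2$ to $I(m,G)$. ∎

Let $m$ be a compactly supported probability measure on a $d$-dimensional vector space, and let $p$ be an inner product on it. Put
$$\Phi_T(m,p)=\frac1T\int_0^TI(m,e^tL)\,dt,$$
where $L$ is any linear map that pulls the Euclidean inner product back to $p$.

**Lemma 7.1.2.** *We have $\Phi_T(m,\exp_pB)\ge\Phi_T(m,p)-\operatorname{tr}B_-$. If $z$ is an integrable random inner product, then*
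$$\mathbb E\,\Phi_T(m,z)\ge\Phi_T(m,\operatorname{bar}z)-o(1)\qquad\text{as }T\to\infty.$$

*Proof.* Use §2.3 with $\lambda=0$ for the measure $e^{t+sA}m$, in $p$-orthonormal coordinates. The mutual information $I$ equals $-\int u\log u$ up to an additive constant. By Lemma 2.3.3 and (2.3),
$$\partial_sI=\operatorname{tr}(A\langle\Sigma\rangle),\qquad\partial_s^2I=\langle\|[A,\Sigma]\|^2\rangle+\partial_t\operatorname{tr}(A^2\langle\Sigma\rangle).$$
Since $\Sigma=\operatorname{Cov}(Z\mid Y)$, we have $0\le\langle\Sigma\rangle\le\mathrm{Id}$. The first formula gives the first assertion.

The second formula gives $\frac{d^2}{ds^2}\Phi_T(m,\exp_psA)\ge-\|A\|^2/T$. Thus, for a matrix $M$ independent of $A$,
$$\Phi_T(m,\exp_pA)\ge\Phi_T(m,p)+\operatorname{tr}(AM)-\min\big(\|A\|^2/T,\,2\sqrt d\|A\|\big).$$
Take $p=\operatorname{bar}z$ and $A=\log_pz$, and use dominated convergence. ∎

### 7.2. A bound by the barycenter

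Let $g_n$ be the position at time $n$ of the $\mu$-walk on the group. Define $B_n(x)$ by
$$\exp_{\sigma_0}B_n(x)=\operatorname{bar}\,(g_n^*\sigma_0)(x).$$
By (2.1), $B_n$ is continuous and $\|B_n\|\le Cn$.

**Proposition 7.2.1.** *We have $n\,h_\mu(\nu)\le\int\operatorname{tr}B_n(x)_-\,d\nu(x)$.*

*Proof.* The chain rule for mutual information gives $h_{\mu^{(n)}}(\nu)=nh_\mu(\nu)$. So we may take $n=1$.

Let $X$ and $g$ be independent, with laws $\nu$ and $\mu$, and put $Y_t=e^tF(gX)+Z$. Since $gX$ has law $\nu$, the chain rule gives
$$I(\nu,e^tF)=I(g;Y_t)+\mathbb E\,I(\nu,e^tF\circ g).$$
Relative entropy is lower semicontinuous, so $\liminf_tI(g;Y_t)\ge I(g;gX)=h_\mu(\nu)$. Therefore
$$h_\mu(\nu)\le\liminf_T\mathbb E\Delta_T(g),\qquad\Delta_T(g)=\frac1T\int_0^T\big[I(\nu,e^tF)-I(\nu,e^tF\circ g)\big]dt.$$

Take a fine finite Borel partition $\{U_i\}$ of $Q$ and points $x_i\in U_i$, discarding null cells. Let $m_i$ be the normalized restriction of $\nu$ to $U_i$, viewed in $T_{x_i}Q$ through the exponential chart. For any embedding $G$,
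$$I(\nu,e^tG)-\sum_i\nu(U_i)I(m_i,e^tG)$$
is the information that the observation carries about the index $i$. By lower semicontinuity, it tends to the entropy of the partition as $t\to\infty$.

By Lemma 7.1.1(b), replacing $F\circ g$ by its derivative at $x_i$ changes $I(m_i,e^tF\circ g)$ by an amount that tends to zero with the mesh, uniformly in $t$ and $i$. Hence
$$\Delta_T(g)=\sum_i\nu(U_i)\big[\Phi_T(m_i,\sigma_0)-\Phi_T(m_i,g^*\sigma_0)\big]+R_T(g),$$
where, for each $g$, $\limsup_T|R_T(g)|$ tends to zero with the mesh.

Lemma 7.1.1(a) gives $|R_T(g)|\le C(1+\ell(g))$. So $\limsup_T\mathbb E|R_T|$ also tends to zero with the mesh. By Lemma 7.1.2, the expectation of the $i$-th bracket is at most $\operatorname{tr}B_1(x_i)_-+o(1)$. Let $T\to\infty$, and then refine the partition. ∎

### 7.3. Proof of Theorem 1.1.6

**7.3.1. Setup.** We use the geometric form of the Oseledets theorem [Ka]. For $\nu$-a.e. $x$ and almost every path of the walk, there is a symmetric operator $\Lambda$ on $T_xQ$ with
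$$\operatorname{dist}\big(g_n^*\sigma_0,\exp_{\sigma_0}n\Lambda\big)=o(n).$$
Its eigenvalues are the Lyapunov exponents. By uniform integrability, the estimate also holds in expectation over paths.

For $W\subset T_xQ$, put
$$\chi(W,\Lambda)=\lim_n\tfrac1nJ(g_n,W),\qquad\chi_x(W)=\mathbb E\,\chi(W,\Lambda).$$
Let $\chi_1<\dots<\chi_r$ be the distinct exponents, and let $E_j$ be the sum of the first $j$ eigenspaces of $\Lambda$. Then
$$\chi(W,\Lambda)=\chi_r\dim W-\sum_{j<r}(\chi_{j+1}-\chi_j)\dim(W\cap E_j).$$
So $\chi_x$ is lower semicontinuous, and
$$\chi_x(W+W')+\chi_x(W\cap W')\le\chi_x(W)+\chi_x(W').$$

**7.3.2. The subbundle.** The following construction is in the spirit of [FK]. Let $\kappa(x)$ be the minimum of $\chi_x$ over all subspaces. By the last inequality, the minimizers are closed under sums. So there is a largest minimizer $V(x)$, and it is $\nu$-measurable in $x$.

We have $\chi_x(W)=\int\chi_{gx}(Dg\,W)\,d\mu(g)$. Taking $W=V(x)$ gives $\kappa\ge P\kappa$. Stationarity forces equality, so almost surely $Dg\,V(x)$ is a minimizer and lies in $V(gx)$. By stationarity again, the two have the same dimension. Thus $V$ is invariant, and $\chi(V)=\int\kappa\,d\nu$.

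By Proposition 7.2.1 and Fatou's lemma, it remains to show that for a.e. $x$,
$$\limsup_n\tfrac1n\operatorname{tr}B_n(x)_-\le-\kappa(x).\tag{7.1}$$

**7.3.3. The limit of the barycenters.** Let $\exp_{\sigma_0}nB_n'$ be the barycenter of $\exp_{\sigma_0}n\Lambda$. By (2.1), $\|B_n'-B_n/n\|\to0$. Let $B$ be a limit point of the $B_n'$.

For symmetric operators $B',B''$, the quantity
$$d_t(B',B'')=t^{-1}\operatorname{dist}(\exp_{\sigma_0}tB',\exp_{\sigma_0}tB'')$$
is nondecreasing in $t$. Call its limit $d_\infty(B',B'')$. For $n\ge t$ and any $B'$,
$$\mathbb E\,d_t(B_n',\Lambda)^2\le\mathbb E\,d_n(B_n',\Lambda)^2\le\mathbb E\,d_n(B',\Lambda)^2\le\mathbb E\,d_\infty(B',\Lambda)^2.$$
Let $n\to\infty$ along the subsequence, and then let $t\to\infty$. We find that $B$ minimizes $\mathbb E\,d_\infty(\cdot,\Lambda)^2$.

Let $\beta_1<\beta_2<\cdots$ be the distinct eigenvalues of $B$, with multiplicities $n_j$. Let $W_j$ be the sum of the first $j$ eigenspaces, with $W_0=0$. Choose a basis adapted to both flags $(W_j)$ and $(E_j)$. The rays defined by $B$ and $\Lambda$ stay at bounded distance from rays that are diagonal in this basis, and those lie in a common flat. Consequently
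$$\mathbb E\,d_\infty(B,\Lambda)^2=\sum_j\Big[n_j\beta_j^2-2\beta_j\big(\chi_x(W_j)-\chi_x(W_{j-1})\big)\Big]+\|\Lambda\|^2.$$
The formula remains valid when the $\beta_j$ are varied slightly. Minimality therefore gives
$$n_j\beta_j=\chi_x(W_j)-\chi_x(W_{j-1}).$$
Sum this over the negative $\beta_j$, and let $W$ be the sum of the corresponding eigenspaces. We get $\operatorname{tr}B_-=-\chi_x(W)\le-\kappa(x)$. This proves (7.1), and hence $h_\mu(\nu)\le-\chi(V)$.

Finally, if $\chi(V)\geq0$ then $h_\mu(\nu)=0$. So $g\nu=\nu$ for $\mu$-a.e. $g$, and by continuity for every $g\in\operatorname{supp}\mu$. ∎
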